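\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\w}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\kk}{\mathsf k}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\hD}{\widehat\Delta}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
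\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A Logarithmic Friction Law]{A Logarithmic Friction Law for the Navier-Stokes Equations with Negligible Forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth time-periodic solutions of the three-dimensional Navier-Stokes equations in the plane Couette geometry whose wall friction and energy dissipation are at least $|\log\nu|^{-C}$, under a body force which is smaller than every power of the viscosity $\nu$ in every $C^k$ norm. Their velocity follows a logarithmic law of the wall. Hence, for such forces, the Doering-Constantin upper bound is sharp up to a power of $\log\nu$. The same construction gives boundary layers which grow in unit time from thickness $\nu|\log\nu|^C$ to thickness $|\log\nu|^{-C}$, so that in Kato's setting the inviscid limit has at best a logarithmic rate. The proof is based on an explicit self-sustaining cycle in a uniform shear, which closes up to exponentially small errors.
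\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

The friction exerted by a slightly viscous fluid on a wall decides whether the Euler equations describe its motion. Indeed, Kato \cite{Ka} proved that solutions of the Navier-Stokes system with the no-slip condition, whose data converge in $L^2$, converge to a smooth Euler flow if and only if their energy dissipation tends to zero with the viscosity $\nu$. Prandtl's laminar theory predicts a boundary layer of thickness $\sqrt\nu$ and a friction of the same order. At high Reynolds number one observes something quite different: the mean velocity is logarithmic in the distance to the wall, and the friction follows the Prandtl-von K\'arm\'an law $|\log\nu|^{-2}$, see \cite{SG}. This leads to three questions:
\begin{itemize}
\item[(a)] When is the laminar description correct?
\item[(b)] How large can the friction of a sustained flow be?
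\item[(c)] How far can a viscous flow move away from a smooth Euler flow in a fixed time?
\end{itemize}

As for (a), the Prandtl system is locally well-posed under Oleinik's monotonicity assumption \cite{OS}. Proofs in the physical variables are due to Masmoudi and Wong \cite{MW}, who had the inviscid limit in view, and to Alexandre, Wang, Xu and Yang \cite{AWXY}; see \cite{JLY} for the global theory. Without monotonicity the system is linearly ill-posed in Sobolev spaces \cite{GD} and well-posed in the Gevrey class $2$ \cite{DG}. The boundary layer expansion holds for analytic data \cite{SC}, for vorticity supported away from the wall \cite{Ma}, and for Gevrey perturbations of concave layers \cite{GMM}. Grenier \cite{Gr} and Grenier and Nguyen \cite{GN} showed that it can be destroyed by perturbations of the data and of the force which are of arbitrarily high order in $\nu$. These instabilities develop in a very short time and do not change the order of magnitude of the energy of the layer.

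As for (b), the dissipation in plane Couette flow is bounded uniformly in $\nu$, by the work of Busse \cite{Bu} and of Doering and Constantin \cite{DC}. The laminar value is $\nu$, and it is an old problem whether solutions come close to the upper bound. Nonlaminar solutions have been computed since Nagata \cite{Na}, and the process which sustains them has been described formally and numerically \cite{HS,Wa}. Kumar \cite{Ku} attained the corresponding bound for the transport of a passive scalar, with velocity fields which are not required to solve a momentum equation.

As for (c), Vasseur and Yang \cite{VY} proved that Leray-Hopf solutions in a periodic channel satisfy
\begin{equation}\label{e:VY}
 \|u(t)-e_1\|_{L^2}^2\le 4\|u(0)-e_1\|_{L^2}^2+Ct+C\nu\log(2+\nu^{-1}).
\end{equation}
Laminar theory would replace $Ct$ by $C\sqrt{\nu t}$. Whether it can be replaced by $o(1)$ is the inviscid limit problem for the Euler flow $e_1$.

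The purpose of this paper is to answer (b) and (c) in three dimensions up to a power of $\log\nu$, when a force of size $O(\nu^\infty)$ is allowed. In both cases the answer has the form of the turbulent friction law. More precisely, we show that a force of size $e^{-\La}$ is enough to sustain forever a friction which is only polynomially small in $\La$. All the energy comes from the motion of the fluid relative to the wall.

We use several known ideas. Producing a prescribed Reynolds stress by oscillations is the principle of convex integration \cite{DS}. Pulses which are seeded by a very small force, amplified by the background flow and finally destroyed by viscosity are a key ingredient of OpenAI's construction of forced blowup \cite{OA}, see also \cite{LR}. A uniform shear has no exponential instability which could amplify such pulses, and our main task is to build an amplifier which the pulses themselves renew. It combines the Orr mechanism \cite{Orr}, the lift-up effect \cite{EP}, and a transient form of Craik's wave-induced instability \cite{Cr,PW}. As in \cite{BM,Ch}, the phases of our oscillations are adapted to the unknown mean flow.

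The paper is organized as follows. We state our results in section \ref{s:main} and explain the approach in section \ref{s:outline}. Section \ref{s:scheme} sets up the approximate scheme and describes one cycle, which is constructed in section \ref{s:cycle}. In section \ref{s:proof} we put the cycles together and prove the main theorems. Some elementary lemmas are proved in appendices \ref{s:A} - \ref{s:C}.

\section{Main Results}\label{s:main}

Let $\T:=\R/2\pi\Z$. In the channel $\mathcal D:=\{(x,y,z)\in\T\times(0,1)\times\T\}$ we consider
\begin{equation}\label{e:NS}
 \p_tu+u\cdot\nabla u+\nabla P=\nu\Delta u+f,\qquad \dv u=0,
\end{equation}
where $u$ and $P$ are periodic in $x$ and $z$. The size of the force is measured by an integer $\La$ with
\begin{equation}\label{e:range}
 |\log\nu|^2\le\La\le\nu^{-p'} .
\end{equation}
Below, $p$, $p'$ and $C$ are positive absolute constants, $\nu$ is sufficiently small, and $o(1)$ tends to zero with $\nu$ uniformly in all other variables. Our forces have the following property: for every $k$ there is $\nu_k>0$ such that
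\begin{equation}\label{e:force}
 \|f\|_{C^k_{t,x,y,z}}\le e^{-\La}\qquad\text{if }\nu\le\nu_k .
\end{equation}
Let $\cW_0(s):=s$ for $s\le1$ and $\cW_0(s):=1+\log s$ for $s\ge1$.

\begin{thm}[Sustained Friction in Plane Couette Flow]\label{t:couette}
For all $\nu$ and $\La$ as in \eqref{e:range}, there exist a smooth force satisfying \eqref{e:force} and a smooth solution of \eqref{e:NS}, both periodic in time, with $u|_{y=0}=0$, $u|_{y=1}=e_1$ and $|u|\le2$, and there exist numbers $\tau_w\ge\La^{-p}$ and $d_0\le\nu\La^p$, such that:
\begin{itemize}
\item[(i)] (Friction) At every point of the walls and at every time, $\nu\p_yu_1=(1+o(1))\tau_w$. The time average of $\nu|\mathcal D|^{-1}\int_{\mathcal D}|\nabla u|^2$ is also $(1+o(1))\tau_w$.
\item[(ii)] (Law of the Wall) For $0\le y\le\frac14$,
\[
 u=\beta\{\cW_0(y/d_0)e_1+o(1)\},\qquad \beta:=\frac{\tau_wd_0}{\nu}=\frac{1+o(1)}{2|\log d_0|}.
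\]
\end{itemize}
\end{thm}

\begin{thm}[Linearly Growing Boundary Layers]\label{t:layer}
For all $\nu$ and $\La$ as in \eqref{e:range}, there exist $c\in[\La^{-p},\frac15]$, $h_0\le\nu\La^p$, a smooth force satisfying \eqref{e:force}, and a smooth solution of \eqref{e:NS} on $[0,\frac1{5c}]$ with $u|_{\p\mathcal D}=0$ and $|u|\le2$, such that at every time
\begin{gather}
 C^{-1}(h_0+ct)\le\|u(t)-e_1\|_{L^2}^2\le C(h_0+ct),\label{e:sep}\\
 \nu\int_{\{\dist(\cdot,\p\mathcal D)\le\nu\La^p\}}|\nabla u(t)|^2\ge\La^{-p}.\label{e:kato}
\end{gather}
\end{thm}

\begin{rem}[The Logarithmic Case]
Take $\La=\lceil|\log\nu|^2\rceil$, so that $f=O(\nu^\infty)$ in every $C^k$. Then the dissipation in theorem \ref{t:couette} is at least $|\log\nu|^{-C}$. Thus no argument which tolerates such forces can improve the bound of \cite{DC} by more than a power of the logarithm. In theorem \ref{t:layer},
\[
 \|u(0)-e_1\|_{L^2}\le\nu^{1/2}|\log\nu|^{C}\qquad\text{and}\qquad\|u(1)-e_1\|_{L^2}\ge|\log\nu|^{-C},
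\]
whereas the laminar error at time $1$ is $\nu^{1/4}$. So the linear growth in \eqref{e:VY} is attained up to a logarithmic factor, and by \eqref{e:kato} the dissipation reaches Kato's layer up to such a factor.
\end{rem}

\begin{rem}[Exponentially Small Forces]
If $\La\approx\nu^{-\eta}$ with a small $\eta>0$, a force of size $\exp(-\nu^{-\eta})$ sustains a friction $\nu^{p\eta}$.
\end{rem}

\begin{rem}[What Is Not Proved]
Both $\tau_w$ and $c$ tend to zero, so we do not disprove the inviscid limit. The force is not zero, and both the force and the initial data depend on $\nu$. The exponent of the logarithm is much larger than the empirical value $2$. We make no claim of stability, and the construction needs three dimensions.
\end{rem}

\section{Difficulties and Outline of Our Approach}\label{s:outline}

A mean profile $V(t,y)$ with a large friction solves $\p_tV-\nu\p_y^2V=\p_y\tau$ for some Reynolds stress $\tau\ge0$, and we have to produce $\tau$ by fluctuations. At a sufficiently small scale the mean flow is the uniform shear $(y,0,0)$. A roll $u_2=e^{-\mu t}\cos(z/r)$, where $\mu=\nu/r^2$, creates in this shear a streak $u_1=-tu_2$. The pair carries momentum towards the wall and then disappears. We call it a \emph{pulse}. There are three difficulties:
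\begin{itemize}
\item[(i)] the force can only seed exponentially small pulses, and the shear amplifies them only algebraically;
\item[(ii)] any other flow used as an amplifier is worn out by the shear and leaves debris behind, while the process has to go on forever;
\item[(iii)] the stress is needed at all distances from the wall, down to the viscous sublayer, and each distance has its own time scale.
\end{itemize}

To deal with (i), we use two-dimensional vorticity of the form $\delta g(\la y)\cos(x-y(t-t_j))$, which we call a \emph{pattern}. It induces almost no velocity outside its thin support, except during a \emph{burst} around the time $t_j$. A burst acts at a distance. It converts a fraction $\delta^2/\la$ of a streak into a roll. If the next burst comes after a time $T$, this roll has produced a streak which is $G=\delta^2T/\la$ times larger than the first one. A train of $n$ bursts therefore amplifies a pulse by $G^n$.

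The first key observation is that a burst has this effect on pulses, but returns distant fluid particles to their original height. It therefore does not damage other patterns, although it displaces them temporarily by many wavelengths.

The second key observation solves (ii). The stress of a pulse with a suitably modulated envelope can write a new pattern, or erase an old one, while the pulse is still weakly nonlinear. In one \emph{cycle}, a train of bursts amplifies three pulses. The first erases the previous train, the second writes the next train, and the third transports momentum.

For (iii), we let many such devices move up and down, each in its own range of heights, and adjust the third pulses so that their total stress is $\tau$. At the edges of the turbulent region the small mismatch is absorbed by viscosity.

All equations are solved by finitely many iterations which lose derivatives. We use norms in which the cost of a derivative is polynomial in the number of iterations. This, together with the possibility of taking $n$ large, gives exponential accuracy at a polynomial price, and hence the logarithmic friction law.

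\section{Approximate Scheme}\label{s:scheme}

\subsection{Parameters and Norms}\label{ss:norms}
We set
\begin{equation}\label{e:par}
\begin{gathered}
 n:=\La^2,\qquad N:=\La^4,\qquad M_0:=\La^{30},\qquad \la:=\La^{p_0},\\
 \e:=\la^{-p_1},\qquad\delta:=\e^4,\qquad T:=\delta^{-10},\qquad\kappa:=T^{-12}.
\end{gathered}
\end{equation}
Constants $C$ never depend on the integers $p_0,p_1$. We choose $p_0$ so large that every power $\La^C$ below is smaller than $\la^{1/4}$, then $p_1$ so large that every $\la^C$ is smaller than $\e^{-1/100}$, and then we take $\La$ large.

A \emph{profile} is a function of some of the variables $t,x,y,\vt,\zeta$ which is $2\pi$-periodic in $x,\vt,\zeta$. Given a set $\mathcal Z$ of vector fields, a weight $X(t,y)>0$ and $M\le M_0$, let
\begin{equation}\label{e:norm}
 \|F\|_{M,X}:=\sum_{k=0}^M\frac{M_0^{-2k}}{k!}\max_{Z_1,\dots,Z_k\in\mathcal Z}\ \sup\frac{|Z_1\cdots Z_kF|}{X}.
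\end{equation}
Unless stated otherwise, $X=1$ and $\mathcal Z=\{\la^{-1}\p_y,\p_\vt,\p_\zeta\}$. By the Leibniz rule and a shift of the index,
\begin{equation}\label{e:alg}
 \|FF'\|_{M,XX'}\le\|F\|_{M,X}\|F'\|_{M,X'},\qquad\|ZF\|_{M-1,X}\le M_0^3\|F\|_{M,X}.
\end{equation}
All cutoff functions are taken in the Gevrey class $2$, so their norms are bounded. A dilation of the variables by a factor within $\e^{1/2}$ of $1$ changes the norm by at most a factor $2$. We use three conventions.

\emph{Loss of derivatives.} The operations below lower $M$. We start from $M=M_0$, and the total loss will be at most $CnN^4\ll M_0$. We therefore omit the index $M$.

\emph{Negligible terms.} A term is negligible if its norm is at most $e^{-N/C}$, and $F\simeq F'$ means that $F-F'$ is negligible. Factors like $\la^{Cn}$ and $\nu^{-C}$ do not affect this property. If $\|\eta\|\le\e^{1/4}$, then $F(y+\eta)$ and $F(\vt+\eta)$ denote Taylor polynomials of degree $N$ in $\eta$. By \eqref{e:alg}, they obey the chain rule up to negligible terms.

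\emph{The symbol $O$.} We write $F=O(X)$ if $\|F\|_{M,X}\le\la^C$. If $F$ depends on data or unknowns, this also asserts that $F$ is Lipschitz in them with constant $\la^C$, up to a loss of derivatives and a negligible error. Here each datum or unknown is measured in its \emph{unit}, that is, relative to the bound imposed on it. All our maps are composed of linear operators, products, and power series near constants. So the Lipschitz bound follows from the same computation as the bound on the size.

Our basic tool is lemma \ref{l:iter}. It solves, uniquely up to negligible terms, any system $F_i=F_i^0+\Phi_i(F)$ with units $X_i$ such that $F_i^0=O(X_i)$ and $\Phi_i(F)=O(\e^{1/16}X_i)$ when $\|F_l-F_l^0\|_{X_l}\le1$ for all $l$. From now on, ``solve'' means solve up to negligible terms.

\subsection{Profile Equations}
Until the end of section \ref{s:cycle} we use local units in which the shear is close to $1$, and $\nu$ denotes the viscosity in these units. We assume
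\begin{equation}\label{e:local}
 \nu\le T^{-10},\qquad\mu:=\nu/r^2\in[T^{-1},2T^{-1}],\qquad\|U_0-y\|\le\e\ \text{ on }|y|\le2\la ,
\end{equation}
where $r$ is the spanwise scale and $U_0(y)$ is the initial shear flow. On $[0,t_*]$, where $\la T\le t_*\le2\la T$, the function $U:=\sum_{i\le N}(\nu t\p_y^2)^iU_0/i!$ solves the heat equation, and $U=U_0+O(T^{-9})$. We cut off $U-y$ outside $|y|\le\frac32\la$.

Let $\nabla:=(\p_x,\p_y)$, $\nabla^\perp:=(\p_y,-\p_x)$ and $\curl F:=\p_yF_1-\p_xF_2$. The average in a variable, say $x$, is $\av F_x$, and $\{F\}_x:=F-\av F_x$. Given a phase $\theta(t,x,y)$, let $\hn:=\nabla+\nabla\theta\,\p_\vt$; a hat on any other operator has the same meaning. We look for a velocity of the form
\begin{equation}\label{e:ansatz}
 u=(B+b+a,\ rW)\big|_{\vt=\theta(t,x,y),\ \zeta=z/r}.
\end{equation}
The three parts are the following.
\begin{itemize}
\item The averaged flow is $B=(U,0)+v$, with $v=(\p_ym,0)+\nabla^\perp\Delta^{-1}q$. Here $m=m(t,y)$, $q=q(t,x,y)$ and $\av q_x=0$.
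\item The patterns have velocity $b=\hn^\perp\phi$ and vorticity $\w(t,x,y,\vt)\simeq\hD\phi$, with $\av\w_\vt=\av\phi_\vt=0$.
\item The pulse $a(t,x,y,\vt,\zeta)\in\R^2$ is even with mean zero in $\zeta$, and $W:=-\p_\zeta^{-1}\widehat\dv\,a$.
\end{itemize}
Then $\dv u=0$. The dependence on $\vt$ is confined to finitely many disjoint closed intervals in $y$, called \emph{zones}, and $\theta$ is only needed there. In the zones $|\nabla\theta|$ is large, and $\phi$ is given by lemma \ref{l:inverse}, whose formula is local in $t$ and $y$. The norms of $m$, $q$ and $v$ always include the weight $e^{-|y|/2}$.

With $D:=\p_t+B\cdot\nabla$ and $\Sigma:=\av{b\otimes b+a\otimes a}_{\vt,\zeta}$, our system is
\begin{align}
 D\theta&=0,\label{e:th}\\
 \p_tm&=\nu\p_y^2m-\av{v_1v_2+\Sigma_{12}}_x,\label{e:m}\\
 (\p_t+U\p_x)q&=\nu\Delta q-v_2\p_y^2U-\{v\cdot\nabla\curl v+\curl\dv\Sigma\}_x,\label{e:q}\\
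 D\w&=\nu\hD\w-b\cdot\nabla\curl B-\{b\cdot\hn\w+\widehat\curl\,\widehat\dv\av{a\otimes a}_\zeta\}_\vt,\label{e:w}\\
 Da&=(\mu\p_\zeta^2+\nu\hD)a-b\cdot\hn a-a\cdot\hn(B+b)-\{a\cdot\hn a+W\p_\zeta a\}_\zeta-\hn\pi,\label{e:a}
\end{align}
where
\[
 \pi:=-r^2\p_\zeta^{-1}\big(DW+(b+a)\cdot\hn W+W\p_\zeta W-(\mu\p_\zeta^2+\nu\hD)W\big).
\]

Let us check that a solution of this system gives a solution of the Navier-Stokes equations. By \eqref{e:th}, the derivative of \eqref{e:ansatz} along $B$ is obtained by applying $D$ to the profiles. The expression inside $\pi$ is odd in $\zeta$, and the definition of $\pi$ is the third momentum equation. Equation \eqref{e:a} is the part of the first two momentum equations with mean zero in $\zeta$. Their mean in $\zeta$ is the planar Navier-Stokes system for $B+b$ with the force $-\widehat\dv\av{a\otimes a}_\zeta$. Its curl is the sum of \eqref{e:w}, \eqref{e:q}, $\p_y^2$ of \eqref{e:m}, and $\p_y$ of the heat equation for $U$. Finally, cutting off the stream function of $v$ between $|y|=\la/2$ and $|y|=\la$ causes a negligible error, and a compactly supported planar field on a cylinder with negligible curl is a gradient up to a negligible term.

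Since $\nabla^\perp\theta\cdot\nabla\theta=0$, we have the cancellation
\begin{equation}\label{e:bracket}
 b\cdot\hn F=\nabla^\perp\phi\cdot\nabla F+(\nabla^\perp\phi\cdot\nabla\theta)\p_\vt F+\p_\vt\phi\,\nabla^\perp\theta\cdot\nabla F .
\end{equation}

Except during bursts, the profiles will not depend on $x$. Then $q=0$, and in the $i$-th zone
\begin{equation}\label{e:phase}
 \theta=\kk_i(x-x_i-\Theta(t,y)),\qquad\p_t\Theta=U+\p_ym,
\end{equation}
with constants $\kk_i\in[\frac12,2]$ and $x_i$. In this case \eqref{e:bracket} equals $\kk_i(\p_y\phi\,\p_\vt F-\p_\vt\phi\,\p_yF)$. The constants $x_i$ do not enter the profile equations. They are arbitrary, and we are free to move a constant from $\Theta$ to $x_i$. A \emph{pattern} is a triple $(\kk_i,\Theta,\w)$ on a zone.

\subsection{One Cycle}
Let $J^0:=[-2,2]$, and let $J^-,J,J^+\subset[5,35]$ be intervals of length $3$ at mutual distance at least $2$. Each of the latter contains $n$ disjoint zones, at distance at least $\frac14$ from its end points. The zones of $J$ are $I_j:=\{|y-y_j|\le\frac1{3n}\}$, $1\le j\le n$, where the $y_j$ have spacing $2/n$ and are placed symmetrically in $J$. Fix an even cutoff function $g\not\equiv0$ supported in $[-1,1]$. Each zone has a burst time $t_i$. Besides $U_0$, the data of a cycle are:
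\begin{itemize}
\item[(D1)] (Live Train) On $I_j$ we have $t_j=jT$, and at $t=0$ the pattern
\[
 \kk_j=1,\qquad\Theta=-t_jU_0,\qquad\w=\w_j:=\delta g(\la(y-y_j))\cos\vt .
\]
\item[(D2)] (Waste) On each zone of $J^-$ we have $t_i\in[-3\la T,-\frac12\la T]$, and at $t=0$ a pattern with $\|\w\|\le\la\delta$ and $\|\Theta/(-t_i)-y\|\le\e^{1/2}$.
\item[(D3)] (Target) On each zone of $J^+$ we have $t_i\in[t_*+\frac T2,t_*+2nT]$, a wave number $\kk_i$, and a profile $\w^+$ with mean zero, supported in the zone, with $\|\w^+\|\le\la\delta$.
\item[(D4)] (Load) We are given $\e_0\in[\e^3,\e^{1/2}]$ and $w(y)$ supported in $J^0$ with $\|w\|\le\la$.
\end{itemize}

\begin{prop}[One Cycle]\label{p:cycle}
There is a divergence-free field $u'$ on $[0,t_*]$, supported in $|y|\le\la$, with $|u'|\le1$, such that $Ue_1+u'$ has the form \eqref{e:ansatz} on each of $2n+1$ time intervals and solves the Navier-Stokes equations up to negligible forces and negligible jumps in time. Moreover:
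\begin{itemize}
\item[(i)] $u'(0)$ is the sum of the velocities of the patterns (D1), (D2) and of a pulse whose profile has norm at most $e^{-\La^2}$.
\item[(ii)] Up to a negligible term, $u'(t_*)$ is the sum of a shear flow $\p_ym_*\,e_1$ with
\begin{equation}\label{e:load}
 m_*=\e_0^2w^2+O(\e^{1/2}\e_0^2),
\end{equation}
of the velocities of the patterns $(\kk_i,(t_*-t_i)(U(t_*)+\p_ym_*),\w^+)$ on $J^+$, and of the velocities of patterns on the zones $I_j$ with
\begin{equation}\label{e:waste}
 \kk_j=1,\qquad\Theta=(t_*-t_j)(y+O(\e)),\qquad\w=\w_j+O(\e\delta).
\end{equation}
\end{itemize}
\end{prop}

\section{Uniform Estimates on One Cycle}\label{s:cycle}

In this section we prove proposition \ref{p:cycle}. We divide $[0,t_*]$ into the $n$ burst intervals $|t-t_j|\le2\la^2$ and the $n+1$ quiet intervals which remain. The increment of a quantity over one interval is denoted by $[\,\cdot\,]$. A zone is \emph{waiting} at time $t$ if $t_i>t$. On the zones of $J^+$ we start with $\w=0$ and $\Theta=-t_iU_0$, and we start with $m=0$.

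The pulse is supported in $J^0\cup J^-\cup J^+$. On this set we define
\begin{equation}\label{e:K}
 \cK_j(y):=\pi\int g(s)^2\frac{e^{-2|y-y_j-s/\la|}}{|y-y_j-s/\la|}\,ds,\qquad G:=\frac{\delta^2T}{\la},\qquad\varpi_j:=\prod_{i=j+1}^n\frac{e^{\mu T}}{G\cK_i},
\end{equation}
where $\pi$ is the usual number. We have $C^{-1}\le\cK_j\le C$, and the norm of $\cK_j^{\pm1}$ with weight $\cK_j^{\pm1}$ is at most $1+C/\la$. As $n\ll\la$, it follows that $\varpi_j^{\pm1}=O(\varpi_j^{\pm1})$. Moreover,
\begin{equation}\label{e:varpi}
 \varpi_n=1,\qquad\varpi_j=O(\delta^8)\ \text{ for }j<n,\qquad\|\varpi_0\|\le\la^{-n}.
\end{equation}
Let $\e_*:=\e_0$ on $J^0$ and $\e_*:=\e/T$ on $J^\pm$. When $j$ bursts have been completed, we write
\begin{equation}\label{e:A}
 a=\varpi_j\e_*\,(A_1,\,A_2/T).
\end{equation}

\begin{defn}[Admissible States]\label{d:adm}
An $x$-independent state $(m,\Theta,\w,a)$ at time $t$ is admissible if
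\[
 \|m\|\le\delta^{3/2},\qquad\|\w-\w(0)\|\le\e^{3/4}\delta,\qquad\|A\|\le\la^2,
\]
if $\|\Theta-(t-t_i)U_0\|\le\e$ on the waiting zones and $\|\Theta/(t-t_i)-y\|\le2\e^{1/2}$ on the others, and if on each waiting zone $I_j$ the profile $\w$ is supported in $|y-y_j|\le1/\la$.
\end{defn}

We treat a burst in subsection \ref{ss:burst} and a quiet interval in subsection \ref{ss:quiet}, and combine them in subsection \ref{ss:amp}.

\subsection{Estimates on a Burst}\label{ss:burst}

\begin{prop}[Effect of a Burst]\label{p:burst}
Assume that the state at $t_j-2\la^2$ is admissible, and let $\mathfrak a:=\varpi_{j-1}\e_*$. Then \eqref{e:th} - \eqref{e:a} has a solution on the $j$-th burst interval whose final velocity is, up to a negligible term, that of an $x$-independent state with the following properties.
\begin{itemize}
\item[(i)] $[m]=O(\delta^2)$, and $[\w]=O(\e\delta)$ on every zone.
\item[(ii)] On $I_j$ the final phase is $\Theta=(t-t_j)(y+O(\e))$. On every other zone,
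\[
 [\Theta]=4\la^2U_0+O(\delta),\qquad[\p_ym]=O(T^{-3/2}).
\]
On the zones $I_i$, $i\ne j$, the support of $\w$ in $y$ does not grow.
\item[(iii)] The initial and final pulses satisfy
\begin{equation}\label{e:kick}
 a_1^{\rm out}=O(\mathfrak a),\qquad a_2^{\rm out}=-\frac{\delta^2}{\la}\cK_j\,a_1^{\rm in}+O(\e^{1/2}\delta^2\mathfrak a).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
We move the origin to $(t_j,x_j,y_j)$ and pass to the frame with velocity $U_0(y_j)$. Then $|t|\le2\la^2$, we still have $U=y+O(\e)$, and the initial phase on $I_j$ is $x-yt+O(\e)$. We transfer the pattern on $I_j$ to $q$, so that initially
\begin{equation}\label{e:qin}
 q=\w^{\rm in}(x-yt,y)+O(\e\delta),\qquad\operatorname{supp}q\subset\{|y|\le1/\la\}.
\end{equation}
The other zones remain in $\w$. For them, $|t_i-t_j|$ lies between $T$ and $6\la T$.

\medskip\noindent\underline{Step 1:} (Function Space)
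We use the norm \eqref{e:norm} with
\[
 \mathcal Z=\{\p_x,\ \la^{-1}\Gamma,\ \la^{1/2}\p_t,\ \p_\vt,\ \p_\zeta\},\qquad\Gamma:=\p_y+t\p_x .
\]
These fields commute with $D_0:=\p_t+y\p_x$ and with $\Delta$, and $\p_y=\Gamma-t\p_x$ costs a factor $\la^C$. The presence of $\la^{1/2}\p_t$ expresses that the burst is slow in this frame. We only consider profiles such that
\begin{equation}\label{e:P}
 \p_xF=0\qquad\text{for }t\le-\tfrac32\la^2,\ |y|\ge1/\la .
\end{equation}

If $H$ and the datum $F^{\rm in}$ satisfy \eqref{e:P}, then so does the solution of $D_0F=H$, and
\begin{equation}\label{e:duh}
 \|F\|\le\la^C(\|F^{\rm in}\|+\|H\|),
\end{equation}
where no time derivatives are taken in $\|F^{\rm in}\|$. Indeed, $D_0Z_1\cdots Z_kF=Z_1\cdots Z_kH$, so it suffices to bound the norm $\|F\|'$ in which the supremum is taken at the initial time only. In a product containing $\la^{1/2}\p_t$, we commute one such factor to the right, using $[\la^{1/2}\p_t,\la^{-1}\Gamma]=\la^{-1/2}\p_x$, and we substitute $\la^{1/2}\p_tF=\la^{1/2}H-\la^{1/2}y\p_xF$. By \eqref{e:P}, only $|y|\le1/\la$ matters in the last term, and there $\|\la^{1/2}y\|\le2\la^{-1/2}$. Hence
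\[
 \|F\|'\le\|F^{\rm in}\|+\La^C\la^{1/2}\|H\|+\La^C\la^{-1/2}\|F\|',
\]
which proves \eqref{e:duh}.

On functions with mean zero in $x$, $\Delta^{-1}$ is the convolution with a kernel which is integrable against $e^{|y|/2}$. It is therefore bounded in our norm. For $|t|\ge\la^2$, we can also invert
\[
 \Delta=(1+t^2)\p_x^2-2t\Gamma\p_x+\Gamma^2
\]
by $N$ terms of the Neumann series around the first term, whose ratio is at most $\La^C\la/|t|$. This second inverse is local in $t$ and $y$, and agrees with the first up to a negligible term. Using a cutoff in $t/\la^2$, we define $v$ with the local inverse for $|t|\ge\frac32\la^2$ and with the exact one for $|t|\le\la^2$. All our operations then preserve \eqref{e:P}.

\medskip\noindent\underline{Step 2:} (Solving the System)
Let
\[
 X:=x-\int_{-2\la^2}^tU\,dt'+\xi,\qquad Y:=y+\eta
\]
be the Lagrangian labels of $B$. Thus $\xi$ and $\eta$ vanish initially, carry the weight $e^{-|y|/2}$, and
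\begin{equation}\label{e:labels}
 D\xi=-v_1+v_2\int_{-2\la^2}^t\p_yU\,dt',\qquad D\eta=-v_2 .
\end{equation}
We solve \eqref{e:th} by $\theta:=\kk_i(X-\Theta^{\rm in}(Y))+\text{const}$. We write \eqref{e:m} - \eqref{e:a} and \eqref{e:labels} in the form $D_0F=H(F)$, with the units
\[
 q,\w:\ \delta,\qquad m:\ \delta^{3/2},\qquad\xi,\eta:\ \e^{-1/2}\delta,\qquad a_1:\ \e^{-1/2}\mathfrak a,\qquad a_2:\ \mathfrak a .
\]
We claim that $H=O(\e^{1/2})$ in these units. First, $v=O(\delta)$, so $D-D_0$ has coefficients $O(\e)$. By lemma \ref{l:inverse}, $\phi=O(\delta T^{-2})$, $b=O(\delta/T)$ and $\hn b=O(\delta)$. By \eqref{e:bracket}, the operator $b\cdot\hn$ has coefficients $O(\delta/T)$. By \eqref{e:varpi}, $\mathfrak a=O(\delta^8)$ on $J^0$, where nothing depends on $\vt$, and $\mathfrak a=O(\delta^8/T)$ on $J^\pm$. Therefore
\begin{equation}\label{e:small}
 \hn a,\ W=O(\delta^7),\qquad\Sigma=O(T^{-3/2}),\qquad\widehat\curl\,\widehat\dv\av{a\otimes a}_\zeta=O(\delta^{15}).
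\end{equation}
Finally, $\nu\hD$ has coefficients $O(T^{-8})$, and $r^2\le T^{-9}$ gives $\hn\pi=O(T^{-5}\mathfrak a)$. So $H$ is $O(\e\delta)$ for $q$ and $\w$, it is $O(\delta^2)$ for $m$, and it is $O(\delta)$ for $\xi$ and $\eta$. The pulse satisfies
\begin{equation}\label{e:alin}
 Da=-\mathbb Aa+O(\delta^3\mathfrak a),\qquad\mathbb A_{il}:=\widehat\p_l(B+b)_i,
\end{equation}
where $\mathbb A_{12}=1+O(\e)$ and the other entries are $O(\delta)$. This proves the claim. Lemma \ref{l:iter} and \eqref{e:duh} give a solution. Inserting it back in the equations, we obtain
\begin{equation}\label{e:sharp}
\begin{gathered}
 q=\w^{\rm in}(x-yt,y)+O(\e\delta),\qquad\w=\w^{\rm in}+O(\e\delta),\\
 m=m^{\rm in}+O(\delta^2),\qquad\xi,\eta=O(\delta),\qquad a=O(\mathfrak a).
\end{gathered}
\end{equation}
Equations \eqref{e:w} and \eqref{e:a} are local in $y$ and their coefficients $B$ do not depend on $\vt$. Hence the iteration preserves the support of $a$, the confinement of the $\vt$-dependence to the zones, and the supports of $\w$ in $J$, where $a=0$.

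\medskip\noindent\underline{Step 3:} (Absence of Resonance)
Let $\mathcal R:=\{t\ge\frac32\la^2,\ |y|\ge\frac1{4n}\}$, and let $F$ be the vector of all unknowns in their units. On $\mathcal R$, the map $H$ is local in $t$ and $y$, commutes with translations in $x$, and has Lipschitz constant $\la^C\e^{1/2}$. Differentiating $y\p_xF\simeq H(F)-\p_tF$ in $x$, we get, for the norms on $\mathcal R$ and up to negligible terms,
\[
 \|y\p_x^2F\|_{M-CN}\le(\la^C\e^{1/2}+\La^C\la^{-1/2})\|\p_xF\|_M .
\]
Dividing by $y$ and inverting $\p_x$ costs $\La^C$. Thus $\|\p_xF\|_{M-CN}\le\frac12\|\p_xF\|_M$ up to a negligible term. After $N$ iterations,
\begin{equation}\label{e:nonres}
 \p_xF\simeq0\qquad\text{on }\mathcal R .
\end{equation}
At the final time we may therefore cut $q$ off to $I_j$ and regard it as a pattern with phase $x-yt$, and we may replace $\w$, $a$, $\xi$, $\eta$ on the other zones and on the support of $a$ by their averages in $x$. Together with \eqref{e:sharp}, this gives (i) and the statement on $I_j$ in (ii). In the rest of the proof we remove $\la^{1/2}\p_t$ from $\mathcal Z$, so that \eqref{e:duh} holds without \eqref{e:P}.

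\medskip\noindent\underline{Step 4:} (Return of the Particles)
The Jacobian $\p_xX\p_yY-\p_yX\p_xY$ is transported by $B$, so it is $\simeq1$. By \eqref{e:nonres}, this reads $\p_y\eta\simeq0$ on $\mathcal R$. Since $\eta$ decays exponentially,
\begin{equation}\label{e:return}
 \eta\simeq0\qquad\text{on }\mathcal R .
\end{equation}
Hence the final phase has the form \eqref{e:phase}, with $[\Theta]\simeq\int U\,dt-\xi$. This is the formula for $[\Theta]$ in (ii).

By \eqref{e:small}, $\Omega:=\curl B$ satisfies $D\Omega=O(T^{-3/2})$ for $|y|\le\la$. For $|y|\ge\frac1{4n}$ its initial value $\Omega^{\rm in}$ depends on $y$ only, so $\Omega=\Omega^{\rm in}(Y)+O(T^{-3/2})$ there. By \eqref{e:return}, $[\p_y^2m]=O(T^{-3/2})$ for $\frac1{4n}\le|y|\le\la$. Integrating from $y=\pm\la$ completes the proof of (ii).

\medskip\noindent\underline{Step 5:} (Conversion of a Streak into a Roll)
On $J^0\cup J^\pm$, let the matrix $\Phi$ solve $D\Phi=-\mathbb A\Phi$ with initial value the identity. Then $\Phi=O(1)$, and \eqref{e:alin} gives $a=\Phi\,a^{\rm in}(Y,\vt,\zeta)+O(\delta^3\mathfrak a)$. By \eqref{e:nonres} and \eqref{e:return},
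\[
 a^{\rm out}=\av{\Phi^{\rm out}}_x\,a^{\rm in}+O(\delta^3\mathfrak a).
\]
Since $a_2^{\rm in}=O(\mathfrak a/T)$, it remains to show that
\begin{equation}\label{e:Phi21}
 \av{\Phi_{21}^{\rm out}}_x=-\delta^2\la^{-1}\cK_j+O(\e^{1/2}\delta^2).
\end{equation}

By \eqref{e:sharp}, $\p_x\theta=O(\delta T)$. As $\phi=O(\delta T^{-2})$, this yields
\begin{equation}\label{e:entries}
 \mathbb A_{11}=-\mathbb A_{22}=\p_xv_1+O(\delta^2),\qquad\mathbb A_{21}=\p_xv_2+O(\delta^3).
\end{equation}
By \eqref{e:sharp} and admissibility, $v=\nabla^\perp\psi+O(\e^{1/2}\delta)$, where
\[
 \psi:=\operatorname{Re}\int\Psi(y,y')e^{i(x-y't)}dy',\qquad\Psi(y,y'):=-\frac\delta2g(\la y')e^{-|y-y'|}.
\]
Here $|y-y'|\ge1$. Therefore $(\Phi_{11},\Phi_{21})=(1+\varphi_1,\varphi_2)+O(\e^{1/2}\delta)$, where
\[
 \varphi_2:=\operatorname{Re}\int\frac{i\Psi}{y-y'}e^{i(x-y't)}dy',\qquad
 \varphi_1:=-\operatorname{Re}\int\Big(\frac{\p_y\Psi}{y-y'}+\frac{\Psi}{(y-y')^2}\Big)e^{i(x-y't)}dy' .
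\]
Indeed, these functions solve $D_0\varphi_2=\p_x^2\psi$ and $D_0\varphi_1=-\p_x\p_y\psi-\varphi_2$. Since $g$ is Gevrey, $\psi,\varphi_1,\varphi_2$ decay like $\exp(-|t/\la|^{1/2}/C)$, so they are negligible at the initial time.

We now average the equation for $\Phi_{21}$ in $x$. The term of first order drops out because $\av{\p_xv_2}_x=0$. Using $\dv v=0$ and \eqref{e:entries}, we obtain
\[
 \p_t\av{\Phi_{21}}_x=\p_y\av{\varphi_2\p_x\psi}_x+\av{\varphi_1\p_x^2\psi}_x+\av{\varphi_2\p_x\p_y\psi}_x+O(\e^{1/2}\delta^2).
\]
The explicit terms may be integrated over $t\in\R$. By Plancherel's formula, the result is
\begin{multline*}
 \pi\int\Big(\p_y\frac{\Psi^2}{y-y'}+\frac{\Psi\p_y\Psi}{y-y'}+\frac{\Psi^2}{(y-y')^2}+\frac{\Psi\p_y\Psi}{y-y'}\Big)dy'\\
 =4\pi\int\frac{\Psi\p_y\Psi}{y-y'}\,dy'=-4\pi\int\frac{\Psi^2}{|y-y'|}\,dy'=-\frac{\delta^2}{\la}\cK_j .
\end{multline*}
This proves \eqref{e:Phi21}.
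\end{proof}

\subsection{Estimates on a Quiet Interval}\label{ss:quiet}

\begin{prop}[Evolution between Bursts]\label{p:quiet}
Assume that the state at the initial time $t_0$ of a quiet interval is admissible, and that $\|\p_ym\|\le T^{-5/4}$ on the waiting zones. Then \eqref{e:th} - \eqref{e:a} has an $x$-independent solution on this interval. With $s:=t-t_0$, it has the following properties.
\begin{itemize}
\item[(i)] On the zones of $J$, $\w-\w(t_0)=O(\e\delta)$ and $m-m(t_0)=O(\delta^2)$, and the support of $\w$ does not grow. On the waiting ones, $m-m(t_0)=O(\delta^2|t-t_i|^{-2})$.
\item[(ii)] The pulse satisfies
\begin{equation}\label{e:lift}
 A(t)=e^{\mu s\p_\zeta^2}\begin{pmatrix}1&-s/T\\0&1\end{pmatrix}A(t_0)+O(\e^{1/2}e^{-\mu s/2}).
\end{equation}
\item[(iii)] On $J^\pm$ and on $J^0$, respectively,
\begin{equation}\label{e:write}
 [\w]=-\int\{\widehat\curl\,\widehat\dv\av{a\otimes a}_\zeta\}_\vt\,dt+O(T^{-1}),\qquad[m]=-\int\av{a_1a_2}_\zeta\,dt+O(T^{-2}).
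\end{equation}
Outside $J^0$ and the zones of $J$, $m-m(t_0)=O(T^{-2})$.
\item[(iv)] On the waiting zones, $\Theta-(t-t_i)U_0$ changes by $O(\delta)$. On the others, $\p_t\Theta=y+O(\e)$.
\end{itemize}
\end{prop}

\begin{proof}
Now $D=\p_t$, and the system is local in $y$, so we can estimate it region by region. The unknowns are $m$, $\w$, $A$ and $\p_tA$, the last one because it occurs in the pressure. The phase is computed from \eqref{e:phase}. We use the following units. For $m-m(t_0)$, we take $\delta^{3/2}|t-t_i|^{-2}$ on the waiting zones of $J$, $\delta^{3/2}$ on its other zones, $\e_0^{3/2}$ on $J^0$, and $T^{-2}$ elsewhere. For $\w$, we take $\delta$ on $J$ and $\e^{3/2}$ on $J^\pm$. For $A$ and $\p_tA$, we take $e^{-\mu s/2}$.

With these bounds, $\int(U-U_0+\p_ym)\,dt=O(T^{-1/4}+\delta^{3/2})$ on the waiting zones, and (iv) follows. In particular, $\p_y\Theta=(t-t_i)(1+O(\e^{1/2}))$ on all zones. Since $K:=|t-t_i|\ge2\la^2$, lemma \ref{l:inverse} applies. Relative to the size of $\w$, it gives $\phi,b_2=O(K^{-2})$ and $b_1=O(K^{-1})$, and $b\cdot\hn$ has coefficients $O(K^{-2})$.

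On the zones of $J$ we have $a=0$. Equations \eqref{e:w} and \eqref{e:m} give
\[
 \p_t\w=O(\e\delta K^{-2}),\qquad\p_tm=O(\delta^2K^{-3}),
\]
the viscous terms being smaller because $K\le6\la T$. Integration yields (i); note that $K$ decreases on a waiting zone.

On the zones of $J^\pm$ we have $T/2\le K\le6\la T$, so $\widehat\p_x$ costs $O(1)$ and $\widehat\p_y$ costs $O(T)$. Hence
\[
 \widehat\p_yb_1=O(\e^{3/2}),\qquad\widehat\p_xb_1,\ \widehat\p_yb_2=O(\e^{3/2}/T),\qquad\widehat\p_xb_2=O(\e^{3/2}/T^2).
\]
By \eqref{e:A}, the function $W$ and the coefficients of $a\cdot\hn$ are $O(\e/T)$ on $J^\pm$. They are $O(\e_0/T)$ on $J^0$, where nothing depends on $\vt$. Furthermore, $\p_yB_1=1+O(\e^{1/2})$, and the pressure and $\nu\hD a$ contribute $O(T^{-5}e^{-\mu s/2})$ to $\p_tA$. So \eqref{e:a} becomes
\[
 \p_tA=\mu\p_\zeta^2A-T^{-1}(A_2,0)+O(\e^{1/2}T^{-1}e^{-\mu s/2}).
\]
On functions with mean zero in $\zeta$, $e^{\mu s\p_\zeta^2}$ has norm at most $Ce^{-\mu s}$. Duhamel's formula gives \eqref{e:lift}.

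On $J^\pm$, the stress term in \eqref{e:w} is $O(\e^2/T)$ and the other terms are $O(T^{-2})$. Also $\p_tm=O(\e^2T^{-3})$ there. On $J^0$ we have $\av{a_1a_2}_\zeta=O(\e_0^2/T)$. Everywhere $\nu\p_y^2m=O(T^{-10})$. This gives (iii). Each of these bounds gains at least $\e^{1/4}$ on the corresponding unit, so lemma \ref{l:iter} applies.
\end{proof}

\subsection{Amplifying, Erasing and Writing}\label{ss:amp}

\begin{proof}[Proof of proposition \ref{p:cycle}]
Let $\chi^\pm$ be cutoff functions supported in $J^\pm$ and equal to $1$ on its zones. Our control is a profile $\sigma(y,\vt)$ with mean zero in $\vt$, supported in the zones of $J^\pm$, with $\|\sigma\|\le\e^{1/4}$. We set
\[
 A^*:=\sqrt8\,\mu T\,w\ \text{ on }J^0,\qquad A^*:=\chi^\pm\sqrt{1+\sigma}\ \text{ on }J^\pm,
\]
and start with $A(0)=(0,A^*\cos\zeta)$. By \eqref{e:varpi} and \eqref{e:A}, part (i) holds.

\medskip\noindent\underline{Step 1:} (Amplification)
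We apply propositions \ref{p:quiet} and \ref{p:burst} alternately, $n$ times each. Let us check that their hypotheses persist. Before the last burst, $\varpi_j=O(\delta^8)$, so the integrals in \eqref{e:write} are $O(\delta^{16})$. Thus on each interval, $\w$ changes by $O(\e\delta)$ and $m$ by $O(\delta^2)$. On a waiting zone, $\Theta-(t-t_i)U_0$ changes by $O(\delta)$, and $\p_ym$ changes by $O(T^{-3/2})$, except in the quiet interval just before its own burst, after which the bound on $\p_ym$ is no longer required. On the other zones, $\Theta/(t-t_i)-y$ is replaced by a convex combination of its old value and a term $O(\e)$.

By \eqref{e:lift}, \eqref{e:kick} and \eqref{e:K}, a quiet interval followed by a burst acts on the normalized pulse by
\[
 (A_1,A_2)\longmapsto e^{\mu T(\p_\zeta^2+1)}(0,\,A_2-A_1)+O(\e^{1/2}).
\]
The linear part fixes $(0,A^*\cos\zeta)$, and its powers are uniformly bounded.

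The constants in all these errors depend only on the bounds assumed in the two propositions. So the errors and their Lipschitz constants accumulate additively, by the discrete Gronwall inequality. As $n\le\la$, the hypotheses persist. At the end $t_0=nT+2\la^2$ of the last burst,
\begin{equation}\label{e:after}
 A=(0,A^*\cos\zeta)+O(\e^{1/2}),\qquad\w=\w(0)+O(\e\delta),\qquad m=O(\delta^2).
\end{equation}

\medskip\noindent\underline{Step 2:} (The Last Quiet Interval)
Proposition \ref{p:quiet} gives \eqref{e:waste}. It also shows that the pulse is negligible at $t_*$, because $\mu(t_*-t_0)\ge\la/2$. By \eqref{e:after} and \eqref{e:lift}, the leading part of the pulse is
\[
 \e_*T^{-1}A^*e^{-\mu s}\cos\zeta\ (-s,1),\qquad s=t-t_0 .
\]
We insert this in \eqref{e:write}. On $J^0$,
\[
 [m]=\frac{\e_0^2(A^*)^2}{2T^2}\int_0^\infty se^{-2\mu s}ds+O(\e^{1/2}\e_0^2)=\e_0^2w^2+O(\e^{1/2}\e_0^2).
\]
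All other contributions to $m$ are $O(\delta^2)$, and $\delta^2\le\e^{1/2}\e_0^2$. This is \eqref{e:load}.

On a zone of $J^\pm$, let $K_0:=t_0-t_i$, so that $\frac13\la T\le|K_0|\le4\la T$. We have $\p_y\Theta=(K_0+s)(1+O(\e^{1/2}))$ and $(A^*)^2=1+\sigma$. Hence
\begin{equation}\label{e:L}
 \w(t_*)=\w(0)+\e^2\mathcal L\sigma+O(\e^{5/2}),
\end{equation}
where, with $\p_1:=\kk_i\p_\vt$ and $\p_2:=\p_y-\kk_i(K_0+s)\p_\vt$,
\[
 \mathcal L:=\frac1{2T^4}\int_0^\infty e^{-2\mu s}\big(s(\p_2^2-\p_1^2)-(s^2-1)\p_1\p_2\big)ds
 =\frac{\kk_i^2K_0^2}{8\mu^2T^4}\big(\p_\vt^2+\la^{-1}\mathcal L'\big).
\]
Here $\mathcal L'$ is a second order operator in $\p_\vt$ and $\la^{-1}\p_y$ with bounded constant coefficients. By \eqref{e:alg}, $N$ terms of the Neumann series give an inverse of $\mathcal L$ on functions with mean zero. It is bounded and preserves supports in $y$.

\medskip\noindent\underline{Step 3:} (Choice of the Control)
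On $J^-$ we want $\w(t_*)=0$. On $J^+$, the desired phase $\Theta^+:=(t_*-t_i)(U(t_*)+\p_ym_*)$ differs from $\Theta(t_*)$ by $O(\delta)$, because $\p_ym_*=O(T^{-3/2})$ there. So we want
\[
 \w(t_*)=\w^+\big(y,\vt+\kk_i(\Theta(t_*)-\Theta^+)\big)=O(\delta).
\]
By \eqref{e:L}, these requirements form a fixed point equation $\sigma=O(\e^{1/2})$, which we solve by lemma \ref{l:iter}. This proves part (ii).
\end{proof}

\section{Proof of the Main Theorems}\label{s:proof}

We return to the original variables, and set
\begin{equation}\label{e:c}
 c:=\e^2\kappa^3/T,\qquad d_1:=\nu/c,\qquad d_0:=d_1/\la .
\end{equation}
Thus $c$ is a fixed negative power of $\La$. We choose $p$ such that $\La^{p}\ge\la^3/c$, and $p':=1/(10p)$.

\subsection{Mean Profiles}
Let $\cF_0(s):=e^s$ for $s\le0$ and $\cF_0(s):=1+\log(1+s)$ for $s\ge0$. Let $\cW$ and $\cF$ be the convolutions of $\cW_0$ and $\cF_0$ with an even nonnegative mollifier supported in $[-\e^2,\e^2]$. Then $1-\cW'$ and $\cF-\cF'$ are nondecreasing, and they vanish for $s\le1-\e^2$ and $s\le-\e^2$ respectively. Fix a nondecreasing Gevrey function $\chi$ with $\chi=0$ on $(-\infty,\frac14]$, $\chi(s)+\chi(1-s)=1$ and $\chi'(\frac12)>0$.

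\medskip\noindent\underline{Couette Flow:}
Let $\beta:=1/(2\cW(1/d_0))$, $\tau_w:=\nu\beta/d_0=c\la\beta$, and
\[
 V:=(1-\chi(y))\beta\cW\Big(\frac y{d_0}\Big)+\chi(y)\Big(1-\beta\cW\Big(\frac{1-y}{d_0}\Big)\Big),\qquad\tau:=\tau_w-\nu\p_yV .
\]
The turbulent region is $\cT:=\{y_-\le y\le y_+\}$, with $y_-:=(1+2\e^2)d_0$ and $y_+:=1-y_-$. Time runs over a circle, whose length is fixed in lemma \ref{l:schedule}.

\medskip\noindent\underline{Growing Layer:}
Here $y\in(0,\infty)$. Let $h(t):=\la^2d_1+ct$, for $t\ge0$ and as long as $h\le\frac14$. Let $\beta:=1/(2\la)$, $\tau_w:=\nu\beta/d_0=c/2$, and
\[
 V:=\Big(1-\chi\Big(\frac yh\Big)\Big)\beta\cW\Big(\frac y{d_0}\Big)+\chi\Big(\frac yh\Big)\Big(1-\beta\cF\Big(\frac{h-y}{d_1}\Big)\Big)+\beta_1(h)\chi_1\Big(\frac yh\Big).
\]
The cutoff function $\chi_1$ has integral $1$ and is supported where $\chi'\ge\frac12\chi'(\frac12)$, and $\beta_1$ is chosen so that $\int_0^\infty(1-V)\,dy=h/2$. Explicitly, $\beta_1=\beta h^{-1}\int(\chi\cF-(1-\chi)\cW)\,dy$, so that $|\beta_1|+h|\beta_1'|\le C\beta|\log\nu|=o(1)$. It follows that $\p_yV>0$ and $\p_tV\le0$. We define
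\[
 \tau:=-\int_y^\infty\p_tV\,dy'-\nu\p_yV .
\]
The integral term is nonincreasing in $y$ and equals $c/2$ at $y=0$. Therefore
\[
 \tau=\tau_w\Big(1-\cW'\Big(\frac y{d_0}\Big)\Big)\ \text{ for }y\le\frac h4,\qquad\tau=c\beta(\cF-\cF')\Big(\frac{h-y}{d_1}\Big)\ \text{ for }y\ge\frac{3h}4 .
\]
In between, $\nu\p_yV\le C\nu/h\le Cc\la^{-2}$, and so $c\beta/2\le\tau\le c/2$. We take $y_-$ as before and $y_+(t):=h-2\e^2d_1$.

\medskip
In both cases, let $\cT'$ be the $4\e^2d_1$-neighborhood of $\cT$ in $y$. Let $\tau^\sharp(t,y)$ be the value of $\tau(t,\cdot)$ at the point of $[y_-,y_+]$ nearest to $y$, and let
\[
 \rho(t,y):=\max\{5d_1,\ \min\{y-y_-,\,y_+-y\}\}.
\]
The following properties are read off from the formulas.
\begin{itemize}
\item[(V1)] $\p_tV-\nu\p_y^2V=\p_y\tau$, the support of $\tau$ lies in $\cT'$, and $0\le\tau\le\tau^\sharp$.
\item[(V2)] $\la^{-C_1}\le\rho\,\p_yV\le\la^{C_1}$ on $\cT'$, for an absolute constant $C_1$.
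\item[(V3)] $\la^{-C}\e^2c\le\tau^\sharp\le\la^Cc$. Outside $\cT$, $\tau^\sharp\le\la^C\e^2c$. In $\cT$ and at distance at least $d_0/2$ from its edges, $\tau^\sharp\ge\la^{-C}c$.
\item[(V4)] On $\cT'$, the $k$-th derivatives in $y$ of $\p_yV$ and $\tau$ are at most $k!^2(\la^C\e^{-4}/\rho)^k$ times $\p_yV$ and $\tau^\sharp$ respectively. Their first derivatives in $t$ are at most $\la^C\e^{-4}c/\rho$ times these quantities.
\end{itemize}

In the rest of this section, $\la^{-k}\p_y^k$ is replaced by $(\kappa\rho/\la)^k\p_y^k$ in the norm \eqref{e:norm}.

\subsection{Schedule of the Cycles}
We use $\la$ devices. Each of them follows a curve $\gamma_j(t)$, along which time is divided into cycles $\alpha=[t_\alpha,t_\alpha^+]$. Let $y_\alpha:=\gamma_j(t_\alpha)$, and let $\rho_\alpha,S_\alpha,\tau_\alpha$ be the values of $\rho,\p_yV,\tau$ at $(t_\alpha,y_\alpha)$. We put
\[
 \ell_\alpha:=\frac1{\lceil1/(\kappa\rho_\alpha)\rceil},\qquad v_0:=\frac{\kappa}{\la^{C_1+4}T},\qquad P_\alpha:=\frac{\la\rho_\alpha}{v_0},
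\]
and define the boxes
\[
 Q_\alpha:=\{|t-t_\alpha|\le P_\alpha,\ |y-y_\alpha|\le\ell_\alpha/4\},\qquad Q_\alpha^*:=\{|t-t_\alpha|\le8P_\alpha,\ |y-y_\alpha|\le2\la\ell_\alpha\}.
\]
Since $cP_\alpha\le\la^C\kappa\ell_\alpha$, it follows from (V4) that on $Q_\alpha^*$ the relative variations of $\rho$, $\p_yV$ and $\tau$ are at most $T^{-10}$.

\begin{lem}[Schedule]\label{l:schedule}
The curves, which lie in $\cT$, and the cycles can be chosen so that:
\begin{itemize}
\item[(i)] $S_\alpha(t_\alpha^+-t_\alpha)\in[\la T,2\la T]$, and during $\alpha$ the curve moves by at most $\ell_\alpha/\la$;
\item[(ii)] at each time, different curves are at distance at least $\rho/(C\la)$;
\item[(iii)] the boxes $Q_\alpha$ cover $\cT$, and each point lies in at most $\la^C$ of the boxes $Q^*_\alpha$.
\end{itemize}
For Couette flow this can be done on the circle of length $\la^2/v_0$, with the number of cycles on each curve divisible by $3$.
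\end{lem}

\begin{proof}
Let $L(t):=\int_{y_-}^{y_+}\rho^{-1}dy\in[1,\La]$. We use the coordinate $s:=\la L^{-1}\int_{y_-}^y\rho^{-1}dy'\in[0,\la]$. Its inverse $y(t,s)$ satisfies $\p_sy=\rho L/\la$ and $|\p_ty|\le Cc$, and $\rho$ is nearly constant on intervals of bounded length in $s$.

Let $\operatorname{tr}(\varsigma):=\dist(\varsigma,2\Z)$. For $0\le j<\la$, let $\varsigma_j(t)$ be a function whose derivative is within a factor $2$ of $v_0/\rho(t,y(t,j))$. For Couette flow we take it linear, with an even increment over the period. For $1\le j<\la$, define the barriers
\[
 s_j^\pm:=j+\tfrac12\operatorname{tr}(\varsigma_j)\pm\tfrac18,
\]
and let $s_0^+:=0$ and $s_\la^-:=\la$. The $j$-th curve is
\[
 s=s_j^++(s_{j+1}^--s_j^+)\operatorname{tr}(\la\varsigma_j),\qquad0\le j<\la .
\]
Neighboring curves differ by at least $\frac14$ in $s$, which gives (ii). Since $s_{j+1}^--s_j^+\ge\frac14$, each curve consists of monotone pieces of duration comparable to $\rho/(\la v_0)$, on which $v_0/C\le|\gamma_j'|\le C\La v_0$. By (V2), in a time between $\la T/\p_yV$ and $2\la T/\p_yV$ it covers a distance between $\la^{-C}\kappa\rho$ and $\kappa\rho/(2\la)$. So we can divide time into cycles as in (i), with the required divisibility. The same bounds show that a curve passes a given height at most $C\la^2$ times during a time $20P_\alpha$, and that each passage through $|y-y_\alpha|\le4\la\ell_\alpha$ takes at most $\la^C$ cycles. This gives the second part of (iii).

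The curves oscillate $\la$ times faster than the barriers. A value $s\in[j+\frac14,j+\frac34]$ is reached by the $j$-th curve while $\operatorname{tr}(\varsigma_j)\le\frac18$. A value $s\in[j-\frac14,j+\frac14]$, $1\le j<\la$, is reached by the $(j-1)$-th curve while $\operatorname{tr}(\varsigma_j)\ge\frac78$. The values within $\frac14$ of $0$ or $\la$ are reached at each oscillation. So every value of $s$ is reached in every time interval of length $C\rho/v_0$, during which $y(t,s)$ moves by much less than $\kappa\rho$. This gives the covering.
\end{proof}

We choose a maximal family of cycles whose boxes $Q_\alpha$ are disjoint, and call these cycles \emph{loaded}. Let $\mathbf 1_\alpha(t)$ be the indicator function of the times with $|t-t_\alpha|\le4P_\alpha$, so that $P_\alpha\le\int\mathbf 1_\alpha\le8P_\alpha$. Let $\chi_\alpha(y)$ be a cutoff function at scale $\ell_\alpha$, equal to $1$ for $|y-y_\alpha|\le\ell_\alpha$ and supported in $|y-y_\alpha|\le2\ell_\alpha$, if $\alpha$ is loaded; let $\chi_\alpha:=0$ otherwise. Boxes which meet have nearly the same size. By Vitali's argument,
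\[
 \Pi:=\sum_\alpha\mathbf 1_\alpha\chi_\alpha^2
\]
is at least $1$ on $\cT$ and has boundedly many nonzero terms at each point. Let $\Pi^\dagger$ be the composition of $\Pi$ with a fixed positive Gevrey function which equals $1/s$ for $s\ge1$. Then $\|\Pi\|+\|\Pi^\dagger\|\le C$, and $\Pi\Pi^\dagger=1$ on $\cT$.

\subsection{Closing the Construction}
The cycle $\alpha$ will add $\p_ym_\alpha$ to the shear flow at time $t_\alpha^+$. We look for the shear flow in the form $\mathcal U=V+\p_yE$, continuous from the right in time. By (V1), it solves the heat equation with these jumps if
\begin{equation}\label{e:E}
 \p_tE-\nu\p_y^2E=\sum_\alpha m_\alpha\,\boldsymbol\delta_{t_\alpha^+}-\tau,
\end{equation}
where $\boldsymbol\delta$ is the Dirac mass. Our unknowns are:
\begin{itemize}
\item a correction $e(t,y)$ of the stress, supported in $\cT'$, with unit $\e^{1/8}\tau^\sharp$;
\item for each cycle, a remainder $R_\alpha(y)$ supported in $|y-y_\alpha|\le\la\ell_\alpha$, with unit $\e^{1/4}\tau_\alpha P_\alpha$;
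\item for each cycle, its waste patterns, with the bounds in (D2).
\end{itemize}
We take the supremum of the norms over all cycles.

\medskip\noindent\underline{Step 1:} (The Shear Flow)
Given the unknowns, define
\[
 w_\alpha:=\chi_\alpha\Big(\frac1{\tau_\alpha P_\alpha}\int\mathbf 1_\alpha\Pi^\dagger(\tau+e)\,dt\Big)^{1/2},\qquad m_\alpha:=\tau_\alpha P_\alpha w_\alpha^2+R_\alpha .
\]
On the support of $\chi_\alpha$, the expression under the root lies between two positive constants, and the terms with $k\ge1$ in its norm add up to $o(1)$. Hence $\|w_\alpha\|\le C$, and $w_\alpha$ is Lipschitz in $e$. The measure
\[
 m_\alpha\boldsymbol\delta_{t_\alpha^+}-\mathbf 1_\alpha\chi_\alpha^2\Pi^\dagger(\tau+e)-\bar R_\alpha,\qquad\bar R_\alpha:=\frac{\mathbf 1_\alpha R_\alpha}{\int\mathbf 1_\alpha},
\]
has integral zero in time. So it has a primitive in time which is supported in $Q_\alpha^*$ and is $O(\tau_\alpha P_\alpha)$. Let $E_1$ be the sum of these primitives. By lemma \ref{l:schedule}, $E_1=O(\tau^\sharp\rho T/\kappa)$. Since $\nu/\rho\le c$ and $cT/\kappa^3=\e^2$, we get
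\begin{equation}\label{e:E1}
 \nu\p_y^2E_1=O(\e^2\tau^\sharp),\qquad\p_y^2E_1=O(\e^2/\rho),\qquad\p_yE_1=O(\e^2\kappa).
\end{equation}

The stress which has not been accounted for, $H:=-(1-\Pi\Pi^\dagger)(\tau+e)$, vanishes in $\cT$ and outside $\cT'$. By (V3), it is $O(\e^2c)$. Lemma \ref{l:edge} gives $E_2$ and $H'$ with $\p_tE_2-\nu\p_y^2E_2=H+H'$, such that $\p_yE_2$ vanishes on the walls. By (V3) and the location of the supports,
\begin{equation}\label{e:E2}
 H'=O(\e^2\tau^\sharp),\qquad\p_y^2E_2=O(\e^2/\rho),\qquad\p_yE_2=O(\e^2).
\end{equation}
For $E:=E_1+E_2$, equation \eqref{e:E} is equivalent to
\begin{equation}\label{e:fix}
 e=H'-\nu\p_y^2E_1-\sum_\alpha\bar R_\alpha .
\end{equation}
The right hand side is $O(\e^{1/4}\tau^\sharp)$.

\medskip\noindent\underline{Step 2:} (The Cycles)
For the cycle $\alpha$ we use the origin $(t_\alpha,y_\alpha)$, the unit of length $\ell_\alpha$, the unit of time $1/S_\alpha$, and the frame with velocity $\mathcal U(t_\alpha,y_\alpha)$. Let $U_0$ be $\mathcal U(t_\alpha)$ in these variables. By (V2), (V4), \eqref{e:E1} and \eqref{e:E2}, $U_0-y=O(\e^2)$ for $|y|\le2\la$. The local viscosity is
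\[
 \frac\nu{S_\alpha\ell_\alpha^2}\le\frac{\la^Cc}{\kappa^2}\le T^{-10}.
\]
We choose $r$ as in \eqref{e:local} and such that $1/(r\ell_\alpha)$ is an integer. For (D4) we take $w=w_\alpha$ and
\[
 \e_0^2:=\frac{\tau_\alpha P_\alpha}{S_\alpha\ell_\alpha^2}\in[\la^{-C}\e^4,\la^C\e^2].
\]
In successive cycles of one curve, we center $J$ at $10,20,30,10,\dots$ in the local variable. The zones of $J^-$ and $J^+$, with their wave numbers and burst times, are the zones of the live trains of the previous and of the next cycle. The target $\w^+$ is the profile (D1) of the next cycle. The units of successive cycles agree up to a relative error $T^{-9}$, and their origins differ by at most $\ell_\alpha/\la$ in $y$. So all the hypotheses of proposition \ref{p:cycle} hold. For the growing layer, the first cycle of each curve has zero waste and the last one has zero target. All wave numbers in $x$ and $z$ are integers in the original variables.

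We now impose two further equations. First, $R_\alpha$ must be the remainder in \eqref{e:load}, which is $O(\e^{1/2}\tau_\alpha P_\alpha)$ in the original units. Second, the waste of the next cycle must be the patterns \eqref{e:waste}, expressed in its variables. A change of frame only adds a constant to $\Theta$. We move a constant to $x_i$ so that $\Theta/(-t_i)-y$ vanishes at the center of the zone. Then $\Theta/(-t_i)-y=O(\e)$, and $\w$ differs by $O(\e\delta)$ from a fixed profile of norm at most $C\delta$.

These two equations and \eqref{e:fix} each gain at least a factor $\e^{1/8}$ on their units. We solve them together by lemma \ref{l:iter}. Afterwards we fix the constants $x_i$: in each zone we take $x_i=0$ in the cycle which writes the pattern, and we carry the constant along until the pattern is erased two cycles later.

Let us count the derivatives. Lemma \ref{l:inverse} and the Taylor polynomials cost $CN$. One interval therefore costs $CN^2$, and all the intervals of a cycle cost $CnN^2$. The choice of $\sigma$ and the present step each multiply the loss by $CN$. The total is $CnN^4$, as announced in subsection \ref{ss:norms}.

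\medskip\noindent\underline{Step 3:} (Assembling)
Let $\tilde u$ be the sum of $\mathcal Ue_1$ and of the fields $u'$ of the running cycles, in the original variables. By lemma \ref{l:schedule}, these fields have disjoint supports, which lie in $\cT'$. During the cycle $\alpha$, $\mathcal U$ solves the heat equation without jumps for $|y-y_\alpha|\le2\la\ell_\alpha$. By Taylor's formula it agrees there, up to a negligible term, with the function $U$ of section \ref{s:scheme}. So $\tilde u$ solves the Navier-Stokes equations up to negligible terms during the cycles.

At $t_\alpha^+$, the shear flow left by the cycle is taken over by the jump of $\mathcal U$. The patterns written on $J^+$ are the live train (D1) of the next cycle, and the patterns left on $J$ are its waste. Thus, up to a negligible term, the jump of $\tilde u$ is the seed of the next pulse.

The length of the time interval and the number of jumps are at most $\nu^{-C}$. All the length scales which occur, of which the smallest are $\ell_\alpha/(\la^CT)$ and $r\ell_\alpha$, are at least $\nu$. Therefore $\tilde u$ satisfies the hypotheses of lemma \ref{l:smooth}. For the growing layer we first have to pass to the channel. We cut off $\mathcal U-1$, which is negligible for $y\ge\frac13$, and we reflect the flow across $y=\frac12$.

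\medskip\noindent\underline{Step 4:} (Conclusion)
Lemma \ref{l:smooth} gives a smooth solution $u$ of \eqref{e:NS}, with the same boundary values as $\tilde u$ and with a force satisfying \eqref{e:force}. The velocity unit of a cycle is $S_\alpha\ell_\alpha\le\la^C\kappa$. So \eqref{e:E1} and \eqref{e:E2} imply
\begin{equation}\label{e:final}
 |u-Ve_1|\le\e\ \text{ for }y\le\tfrac12,\qquad\nu\p_yu_1=(1+o(1))\tau_w\ \text{ for }y\le d_0/2,
\end{equation}
and the corresponding statements hold in the upper half of the channel. In particular, $|u|\le2$.

For Couette flow, $\tau_w\ge c$. The energy identity over one period shows that the mean dissipation equals the mean work of the upper wall, up to the work of $f$, which is $o(\tau_w)$. Since $\e\ll\beta$, theorem \ref{t:couette} follows from \eqref{e:final}.

For the growing layer, let $h_0:=\la^2d_1$. We have $|u-e_1|\ge\frac12$ for $y\le h/4$. For $h\le y\le\frac12$ we have $|\tilde u-e_1|\le Ce^{-(y-h)/(2d_1)}$, by the formula for $V$ and lemma \ref{l:edge}. This gives \eqref{e:sep}. By \eqref{e:final}, the dissipation in $\{y\le d_0/2\}$ is at least $\tau_w^2d_0/\nu=c/(4\la)$. This gives \eqref{e:kato}, and completes the proof of theorem \ref{t:layer}. \qed

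\appendix

\section{Iteration with Loss of Derivatives}\label{s:A}

\begin{lem}[Approximate Fixed Points]\label{l:iter}
Assume that, for all $M$ under consideration, $\Phi$ maps the ball $\|F-F^0\|_{M+d}\le1$ into the ball $\|\cdot\|_M\le1$, and that on the first ball
\[
 \|\Phi(F)-\Phi(F')\|_M\le\tfrac12\|F-F'\|_{M+d}+\epsilon',
\]
where $\epsilon'$ is negligible. Then the $N$-th iterate $F$ of $F\mapsto F^0+\Phi(F)$, starting from $F^0$, satisfies $F\simeq F^0+\Phi(F)$. Any two such approximate solutions in the ball differ by a negligible term. If $F^0+\Phi$ is Lipschitz in a parameter, then so is $F$, with at most twice the constant. The loss of derivatives is at most $(N+1)d$.
\end{lem}

\begin{proof}
The $i$-th iterate lies in the ball after a loss of $id$ derivatives. Measured with this loss, the distances $x_i$ between successive iterates satisfy $x_{i+1}\le\frac12x_i+\epsilon'$, so that $x_N\le2^{-N}+2\epsilon'$. The same recursion holds for the distance between two approximate solutions. It holds with an additional constant term for the distance between the iterates for two values of the parameter.
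\end{proof}

By the choice of $p_1$, the hypotheses hold when $\Phi=O(\e^{1/16})$ in the units of the unknowns. The solution is given by a finite formula, so it is smooth in the space variables and has every symmetry and support property which the iteration preserves.

\begin{lem}[Local Stream Function]\label{l:inverse}
Let $\kk\in[\frac12,2]$ and assume $\|K^{-1}\nabla\theta-(0,\pm\kk)\|\le\la^{-1}$ on a zone. In a quiet interval let $K=K(t)\ge\la^2$, and in a burst interval let $K\ge T/2$ be constant. For $\w$ with mean zero in $\vt$, the equation $\hD\phi\simeq\w$ has a solution with mean zero and $\|K^2\phi\|\le C\|\w\|$. It is unique up to negligible terms, Lipschitz in $K^{-1}\nabla\theta$, and given by a formula which is local in $t$ and $y$. The loss of derivatives is at most $CN$.
\end{lem}

\begin{proof}
We have
\[
 \hD=|\nabla\theta|^2\p_\vt^2+\big(2\nabla\theta\cdot\nabla\p_\vt+(\Delta\theta)\p_\vt+\Delta\big).
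\]
By \eqref{e:alg}, $K^2|\nabla\theta|^{-2}$ has bounded norm, so the first term has an inverse of norm at most $CK^{-2}$. The operator $\nabla$ costs $\La^C\la$ in a quiet interval and $\la^C$ in a burst interval. In both cases the Neumann series has ratio at most $\La^C/\la$, and we keep $N$ terms of it.
\end{proof}

\section{The Heat Equation near the Edges}\label{s:B}

We use the notation and the norms of section \ref{s:proof}.

\begin{lem}[Viscous Absorption]\label{l:edge}
Let $H$ vanish in $\cT$ and outside $\cT'$. There are functions $E_2$ and $H'$, which depend linearly on $H$ and are supported where $\rho=5d_1$, such that $\p_tE_2-\nu\p_y^2E_2=H+H'$, $\p_yE_2=0$ on the walls, and
\[
 \|H'\|+\nu\|\p_y^2E_2\|+\nu d_1^{-1}\|\p_yE_2\|\le\la^C\|H\| .
\]
The function $H'$ is supported in $\cT$, at distance at least $d_0/2$ from its edges. For the growing layer, the bounds hold with the weight $e^{-(y-h)/(2d_1)}$ for $y\ge h$.
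\end{lem}

\begin{proof}
We treat each edge separately. Near a wall, say $y=0$, we solve $\p_tZ-\nu\p_y^2Z=H$ on $(0,4d_0)$, with the Neumann condition at $0$ and the Dirichlet condition at $4d_0$. By reflection, this is the heat equation for functions with mean zero on a circle of length $16d_0$. Near the moving edge we solve the same equation on the line. With $y':=y-h$ and $Z=e^{-y'/(2d_1)}\tilde Z$, it becomes
\[
 \p_t\tilde Z-\nu\p_{y'}^2\tilde Z+\frac\nu{4d_1^2}\tilde Z=e^{y'/(2d_1)}H,
\]
because $c=\nu/d_1$. We take zero initial data for the growing layer, and the periodic solution for Couette flow.

Let $d=d_0$ in the first case and $d=d_1$ in the second. In both cases the semigroup $\mathcal S$ satisfies
\[
 \|\p_y^k\mathcal S(s)\|_{L^\infty\to L^\infty}\le C(\nu s)^{-k/2}e^{-\nu s/(Cd^2)},\qquad k=0,1,2 .
\]
Let $l:=\kappa d_1/\la$. In Duhamel's formula for the second derivative, we let the derivatives fall on the source when $\nu s\le l^2$. This gives
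\[
 \frac\nu{d^2}|Z|+\frac\nu d|\p_yZ|+\nu|\p_y^2Z|\le C\log(d/l)\big(\sup|H|+l^2\sup|\p_y^2H|\big)
\]
near the wall, and the same bound for $\tilde Z$ in terms of its source. These bounds also apply to all derivatives in $y$, and $\log(d/l)\le\la$.

Finally, let $E_2$ be the product of $Z$ with a cutoff function which passes from $1$ to $0$ between $2d_0$ and $3d_0$ in the first case, and from $0$ to $1$ between $h-2d_1$ and $h-d_1$ in the second. The commutator with the heat operator is $H'$.
\end{proof}

\section{Smoothing in Time}\label{s:C}

Let $\mathbb P$ be the Leray projector in $\mathcal D$, which is bounded on every $H^k$, and let $\cN(u):=\mathbb P(\nu\Delta u-u\cdot\nabla u)$.

\begin{lem}[Removing the Jumps]\label{l:smooth}
Let $\tilde u$ be smooth in space, divergence-free, of bounded variation in time, and with constant tangential boundary values. Assume that for every $k$ and all sufficiently small $\nu$, $\|\tilde u\|_{L^\infty H^k}\le\nu^{-C_k}$ and the measure $\p_t\tilde u-\cN(\tilde u)$ has total mass at most $\nu^{-C_k}e^{-\La^2}$ in $H^k$. Then there is a smooth solution $u$ of \eqref{e:NS} with the same boundary values and with a force satisfying \eqref{e:force}, such that $\|u-\tilde u\|_{L^\infty C^1}\le e^{-\La}$. It is periodic if $\tilde u$ is. Otherwise it is defined on the time interval shortened by $e^{-4\La}$.
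\end{lem}

\begin{proof}
Let $u:=\mathcal M\tilde u$, where $\mathcal M$ is a one-sided mollification in time at scale $e^{-4\La}$, and let $f:=\p_tu-\cN(u)$. Then \eqref{e:NS} holds for a suitable pressure. By \eqref{e:range}, every fixed power of $1/\nu$ is smaller than $e^{\La/4}$ for small $\nu$. The hypotheses show that $\tilde u$ varies by at most $\nu^{-C_k}e^{-4\La}$ in $H^k$ during a time $e^{-4\La}$. Since $\p_tu=\mathcal M\cN(\tilde u)+\mathcal M(\p_t\tilde u-\cN(\tilde u))$, it follows that
\[
 \|u-\tilde u\|_{L^\infty H^k}+\|f\|_{L^\infty H^k}\le e^{-3\La}.
\]

To bound the time derivatives, define the polynomial maps $\cN_0(u):=u$ and $\cN_{i+1}(u):=\cN_i'(u)\cN(u)$. By the chain rule, $\p_t\cN_i(\tilde u)-\cN_{i+1}(\tilde u)$ has total mass at most $\nu^{-C_{i,k}}e^{-\La^2}$ in $H^k$. By induction on $i$,
\[
 \|\p_t^iu-\mathcal M\cN_i(\tilde u)\|_{L^\infty H^k}\le\nu^{-C_{i,k}}e^{4i\La-\La^2}\le1 .
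\]
Hence every derivative of $u$, and therefore of $f$, is bounded by a power of $1/\nu$. Interpolation in time with the bound $e^{-3\La}$ gives \eqref{e:force}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AWXY} R. Alexandre, Y.-G. Wang, C.-J. Xu and T. Yang, \emph{Well-posedness of the Prandtl equation in Sobolev spaces}, J. Amer. Math. Soc. 28 (2015).

\bibitem{BM} J. Bedrossian and N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES 122 (2015).

\bibitem{Bu} F. H. Busse, \emph{Bounds for turbulent shear flow}, J. Fluid Mech. 41 (1970).

\bibitem{Ch} C. Cheverry, \emph{Cascade of phases in turbulent flows}, Bull. Soc. Math. France 134 (2006).

\bibitem{Cr} A. D. D. Craik, \emph{Wave-induced longitudinal-vortex instability in shear flows}, J. Fluid Mech. 125 (1982).

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009).

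\bibitem{DG} H. Dietert and D. G\'erard-Varet, \emph{Well-posedness of the Prandtl equations without any structural assumption}, Ann. PDE 5 (2019).

\bibitem{DC} C. R. Doering and P. Constantin, \emph{Energy dissipation in shear driven turbulence}, Phys. Rev. Lett. 69 (1992).

\bibitem{EP} T. Ellingsen and E. Palm, \emph{Stability of linear flow}, Phys. Fluids 18 (1975).

\bibitem{GD} D. G\'erard-Varet and E. Dormy, \emph{On the ill-posedness of the Prandtl equation}, J. Amer. Math. Soc. 23 (2010).

\bibitem{GMM} D. G\'erard-Varet, Y. Maekawa and N. Masmoudi, \emph{Gevrey stability of Prandtl expansions for 2-dimensional Navier-Stokes flows}, Duke Math. J. 167 (2018).

\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).

\bibitem{GN} E. Grenier and T. T. Nguyen, \emph{$L^\infty$ instability of Prandtl layers}, Ann. PDE 5 (2019).

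\bibitem{HS} P. Hall and F. T. Smith, \emph{On strongly nonlinear vortex/wave interactions in boundary-layer transition}, J. Fluid Mech. 227 (1991).

\bibitem{JLY} H. Jia, Z. Lei and C. Yuan, \emph{Global well-posedness and regularity of the dynamical Prandtl equation}, arXiv:2606.13134.

\bibitem{Ka} T. Kato, \emph{Remarks on zero viscosity limit for nonstationary Navier-Stokes flows with boundary}, in: Seminar on Nonlinear Partial Differential Equations, Springer, 1984.

\bibitem{Ku} A. Kumar, \emph{Three dimensional branching pipe flows for optimal scalar transport between walls}, Nonlinearity 37 (2024).

\bibitem{LR} Z. Lei and X. Ren, \emph{Finite-time blowup for Navier-Stokes with smooth forcing, Parts I and II}, arXiv:2609.35406 and arXiv:2611.06869.

\bibitem{Ma} Y. Maekawa, \emph{On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane}, Comm. Pure Appl. Math. 67 (2014).

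\bibitem{MW} N. Masmoudi and T. K. Wong, \emph{Local-in-time existence and uniqueness of solutions to the Prandtl equations by energy methods}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{Na} M. Nagata, \emph{Three-dimensional finite-amplitude solutions in plane Couette flow: bifurcation from infinity}, J. Fluid Mech. 217 (1990).

\bibitem{OS} O. A. Oleinik and V. N. Samokhin, \emph{Mathematical Models in Boundary Layer Theory}, Chapman \& Hall/CRC, 1999.

\bibitem{OA} OpenAI, \emph{Finite time blowup for Navier-Stokes}, preprint, 2026.

\bibitem{Orr} W. M'F. Orr, \emph{The stability or instability of the steady motions of a perfect liquid and of a viscous liquid}, Proc. Roy. Irish Acad. A 27 (1907).

\bibitem{PW} W. R. C. Phillips and Z. Wu, \emph{On the instability of wave-catalysed longitudinal vortices in strong shear}, J. Fluid Mech. 272 (1994).

\bibitem{SC} M. Sammartino and R. E. Caflisch, \emph{Zero viscosity limit for analytic solutions of the Navier-Stokes equation on a half-space, I and II}, Comm. Math. Phys. 192 (1998).

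\bibitem{SG} H. Schlichting and K. Gersten, \emph{Boundary-Layer Theory}, 8th edition, Springer, 2000.

\bibitem{VY} A. F. Vasseur and J. Yang, \emph{Boundary vorticity estimates for Navier-Stokes and application to the inviscid limit}, SIAM J. Math. Anal. 55 (2023).

\bibitem{Wa} F. Waleffe, \emph{On a self-sustaining process in shear flows}, Phys. Fluids 9 (1997).

\end{thebibliography}

\end{document}
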